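# Small-Time Global Exact Controllability of the Landau–Lifshitz–Gilbert Equation from an Arbitrary Open Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree is the only obstruction to exact controllability to trajectories for the Landau–Lifshitz–Gilbert equation on $\mathbb T^2$. The initial energy is arbitrary, and both the control time and the open set carrying the applied field may be arbitrarily small. In particular, a localised field can prevent blow-up. We first show that a rapid oscillation along a great circle, fed from the control region, acts as a moving Dirichlet obstacle. This rests on a Morawetz estimate for the unstable linearised system. A comb of such obstacles then simulates a distributed control, and a transversality argument carries this control to every point of the torus.

## 1. Introduction

The Landau–Lifshitz–Gilbert (LLG) equation governs the magnetization $m:\mathbb T^2\times[0,T]\to\mathbb S^2$ of a periodic ferromagnetic film, where $\mathbb T^2=\mathbb C/(2\pi\mathbb Z+2\pi i\mathbb Z)$. With exchange energy and an applied field $u$ acting in a non-empty open set $\omega$, it reads
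$$
\partial_tm=(\alpha+\gamma\,m\times)\big(\Delta m+|\nabla m|^2m+\chi_\omega(u-(u\cdot m)m)\big),\qquad m(\cdot,0)=m_0. \tag{1.1}
$$
Here $\alpha>0$ and $\gamma\in\mathbb R$ are arbitrary. The case $\gamma=0$ is the harmonic map heat flow.

A *strong solution* belongs to $C([0,T];H^1)\cap L^2(0,T;H^2)$. For $u=0$ and $m_0\in H^1(\mathbb T^2;\mathbb S^2)$, a unique strong solution exists for a short time and is smooth for $t>0$ [11, 17]. Strong solutions conserve the degree. In two dimensions, smooth solutions can blow up in finite time [5, 19].

### 1.1. Literature review

Jiao and Tai [12] proved local exact controllability to trajectories for (1.1) at small energy, using a Carleman estimate in the tradition of [10]. They reach an arbitrary constant state from small-energy data in a sufficiently long time, and explain why their method cannot make this time small. They also treat data in a hemisphere, with an additional field acting on the whole torus. Such a field was used earlier by Liu [14] for the harmonic map heat flow. Other results with non-localised fields concern domain walls [4] and low-mode forcing [3, 16].

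For large data and localised controls, Coron and Xiang [9] treated the harmonic map heat flow from a circle to a sphere. They obtained global controllability to harmonic maps in large time, and small-time controllability between homotopic harmonic maps. For wave maps from a circle, global controllability is equivalent to homotopy [8]. In two dimensions, Xiang [20] asked whether controls can prevent blow-up, and showed that they can for a class of corotational data on the disc.

We use several known ideas.

- The reduction to the heat equation along a geodesic, and the freedom to deform a map inside $\omega$, come from [9].
- The use of a large auxiliary trajectory is Coron's return method [7], and the enlargement of the set of controls is in the spirit of [2].
- The linear estimate combines Morawetz multipliers [15] with Agmon–Hörmander norms [1].
- We also use Runge approximation for the heat equation [13], a series of Vekua type [18], and the effect of many small Dirichlet obstacles [6].

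### 1.2. Main results

**Theorem 1.1 (Small-time global exact controllability).** *Let $\omega\subset\mathbb T^2$ be a non-empty open set, $T>0$ and $m_0\in H^1(\mathbb T^2;\mathbb S^2)$. Let $\overline m$ be a strong solution of the uncontrolled equation on $[0,T]$. The following are equivalent.*

1. *$\deg m_0=\deg\overline m(\cdot,0)$.*
2. *There is $u\in C_c^\infty(\omega\times(0,T);\mathbb R^3)$ such that the strong solution of (1.1) exists on $[0,T]$, is smooth for $t>0$, and satisfies $m(\cdot,T)=\overline m(\cdot,T)$.*

**Corollary 1.1 (Switching in arbitrary time).** *For every $T>0$, every $m_0\in H^1(\mathbb T^2;\mathbb S^2)$ can be steered exactly, at time $T$, to any harmonic map of the same degree. In particular, data of degree zero can be steered to any constant.*

**Corollary 1.2 (Prevention of blow-up).** *For every $m_0\in H^1(\mathbb T^2;\mathbb S^2)$ and $T>0$, there is a smooth field supported in $\omega$ for which the solution is smooth for all $t>0$ and stationary for $t\ge T$.*

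These results remove the small-energy assumption, the waiting time, the hemisphere condition and the non-localised field from [12]. We do not estimate the cost of the control.

The proof starts from a map that winds rapidly along the equator, with a phase $\theta$ solving the heat equation. A small displacement $z$ from the equator then sees the potential $|\nabla\theta|^2$. We choose $\theta$ exponentially large inside a moving region attached to $\omega$, and exponentially small outside it. In the limit, the boundary of this region imposes the Dirichlet condition $z=0$.

The main difficulty is that the potential has the unstable sign, so the Cauchy problem amplifies errors at a doubly exponential rate. We therefore do not solve a Cauchy problem. The unstable modes are waves which can leave through $\omega$, and a Morawetz estimate solves the linearised system with a bound uniform in the frequency.

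A level curve of the longitude of $m$ is mapped into a great circle. Hence thin obstacles can follow such curves, and a dense comb of them simulates any field supported in the strip they cover. Finally, for a generic map, chains of strips reach every point of the torus.

### 1.3. Notation and organisation

We put $B=(\alpha+i\gamma)^{-1}=a-ib$, so that $a>0$. We write $w=w_1+iw_2$ and use real inner products. The map $\Pi$ is the radial projection onto $\mathbb S^2$. After shrinking $\omega$, we assume that it is a disc.

Section 2 contains local preliminaries. Section 3 states the obstacle result and constructs an approximate solution. Section 4 proves the Morawetz estimate, and Section 5 deduces linear solvability. Section 6 contains the fixed point arguments and the proofs of the main results.

## 2. Charts and local exact controllability

For a smooth map $m$, set
$$u[m]=(a-b\,m\times)\partial_tm-\Delta m-|\nabla m|^2m .$$
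If this field vanishes outside $\omega$, then $m$ solves (1.1) with $u=u[m]$. We call $m$ *free* where $u[m]=0$. A *trajectory* is a smooth map on $\mathbb T^2\times[t_0,t_1]$ which is free outside $K\times[t_0,t_1]$ for some compact $K\subset\omega$.

Given a smooth map $v$, choose holomorphic charts of $\mathbb S^2$ centred at $v(x,t)$, with values in $T_{v(x,t)}\mathbb S^2$ and differential equal to the identity. Convex combinations of such charts are again charts, so they may be prescribed locally. A map near $v$ is then a section $w$ of the complex line bundle $v^*T\mathbb S^2$. It is free if and only if
$$
B\partial_tw-\Delta w-F(x,t,w,\nabla w)=-u[v], \tag{2.1}
$$
where $F$ is smooth, has degree two in $\nabla w$, and satisfies $F(x,t,0,0)=0$.

In the Mercator chart $\Psi=\theta+iz\mapsto(\operatorname{sech}z\cos\theta,\operatorname{sech}z\sin\theta,\tanh z)$, the free equation is
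$$
B\partial_t\Psi-\Delta\Psi-i\tanh z\;\nabla\Psi\cdot\nabla\Psi=0. \tag{2.2}
$$
Interior parabolic estimates and the inequality $\|\nabla w\|_{L^{2p}}^2\lesssim\|w\|_{L^\infty}\|w\|_{W^{2,p}}$ give the following fact.

**(R)** Where $u[v]=0$, a smooth solution of (2.1) which is small in $L^\infty$ is small in every $C^k$ on interior subsets.

**Lemma 2.1 (Filling).** *Let $K\subset\omega$ be compact, and let $m$ be smooth and free on $(\mathbb T^2\setminus K)\times[t_0,t_1]$. Suppose that $m(t_0)$ and $m(t_1)$ have smooth extensions to $\mathbb T^2$ of the same degree. Then a trajectory joins these extensions and equals $m$ outside a compact subset of $\omega$. Smooth extensions given on time intervals at the two ends can be retained on slightly shorter intervals.*

*Proof.* Take a closed disc $D\subset\omega$ containing $K$ in its interior. The data on $\partial(D\times[t_0,t_1])$ define a map between two-spheres. Up to sign, its degree is the difference of the two given degrees, hence zero. So it extends to $D\times[t_0,t_1]$, and the extension can be smoothed. ∎

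In particular, trajectories can be concatenated. Outside a compact subset of $\omega$, the junction is smooth by parabolic regularity.

**Lemma 2.2 (Local exact controllability).** *Let $v$ be a smooth map on $\mathbb T^2\times[t_0,t_1]$. There is $\delta>0$ with the following property. Let $t_0\le s\le(t_0+t_1)/2$, let $m$ be a trajectory on $[s,t_1]$, and let $m^0$ be smooth, with*
$$\sup_t\|m(t)-v(t)\|_{C^2}\le\delta,\qquad\|m^0-v(s)\|_{C^2}\le\delta .$$
*Then a trajectory on $[s,t_1]$ joins $m^0$ to $m(t_1)$.*

*Proof.* We use [12, Proposition 3.1]. It states that, for bounded real matrices $B_j,\Gamma$ and any non-empty open set $\omega'$, the system
$$\partial_tW-(\alpha+i\gamma)\Delta W-\textstyle\sum B_j\partial_jW-\Gamma W=\chi_{\omega'}f\quad\text{on }\mathbb T^2$$
can be driven from $W_0$ to zero in any given time, with $\|f\|_{L^\infty}\le C\|W_0\|_{L^2}$. The constant depends on $B_j,\Gamma$ only through their sup norms.

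Trivialise $v^*T\mathbb S^2$ outside a small disc $\omega'\Subset\omega$. Let $W$ be the difference between the coordinates of the unknown map and of $m$. Subtract the two equations (2.1), and cut off the lower-order terms and the initial datum near $\omega'$. By the mean value theorem we obtain a system of the above form. Its coefficients are bounded and depend continuously on $W$ in a small ball of $C([s,t_1];C^1)$.

For frozen $W$, the controlled solutions are $O(\delta)$ in $W^{2,1}_p$, $p>4$, by maximal regularity. This space embeds compactly in $C([s,t_1];C^1)$. Kakutani's theorem gives a fixed point, as in [12, Section 5]. The resulting map is smooth and free outside a compact subset of $\omega$, and Lemma 2.1 applies. ∎

## 3. An approximate solution near moving obstacles

The following proposition is the analytic core of the paper. Its proof is completed in Section 6.1.

**Proposition 3.1 (Moving obstacles).** *Let $I$ be a compact interval. Let $\Upsilon_j(\zeta,t)$ be finitely many polynomials which, for $t\in I$, embed the closed unit disc onto pairwise disjoint sets $O_j(t)\subset\mathbb T^2$. Let $K\subset\omega$ be a compact set whose interior contains all the centres $\Upsilon_j(0,t)$. Let $v$ be free outside the $O_j(t)$ and smooth up to their boundaries. Assume that $v$ maps $\partial O_j(t)$ into an open half of a great circle which does not depend on $t$.*

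*Then, for every $\delta>0$ and every compact $I'\subset\operatorname{int}I$, there is a smooth free map on $(\mathbb T^2\setminus K)\times I'$ which is $\delta$-close to $v$, together with two spatial derivatives, at distance at least $\delta$ from the obstacles.*

Use a time-dependent diffeomorphism which makes the obstacles stationary and is given by $\Upsilon_j$ near each of them. Write $\zeta=e^{-g}$ and $g=\xi+i\eta$, so that $\xi>0$ inside the obstacle. Fix $\xi_0$ such that $\{\xi\ge\xi_0-1\}\subset K$.

For small $c>0$, the *collars* $\{-4c\le\xi\le\xi_0+4\}$ are disjoint. On a collar,
$$\Delta=\rho_0^{-1}(\partial_\xi^2+\partial_\eta^2),$$
and the physical time derivative is $\partial_t+X\cdot\nabla$, with $\rho_0>0$ and $X$ smooth. There we use the Mercator chart whose equator is the given great circle. Thus $v$ is represented for $\xi\le0$ by $\Psi^{\rm out}=\theta^{\rm out}+iz^{\rm out}$, and $z^{\rm out}=0$ at $\xi=0$. We shrink $I$ slightly several times without renaming it.

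### 3.1. Continuation of the phase

Consider the following *transmission problem*. Outside the obstacles, $w$ solves the linearisation of (2.1) at $v$ with source $e$. For $0<\xi<\xi_0+3$, $w$ is real and solves $a\partial_tw-\Delta w=e_1$, with the physical derivatives. Both $w$ and $\partial_\xi w_1$ are continuous across $\xi=0$, and $w=0$ at $\xi=\xi_0+3$. Let $\mathcal H^k=\bigcap_{l\le k}H^l_tH_x^{2(k-l)}$, taken separately on the two sides of $\xi=0$.

**Lemma 3.1 (Transmission problem).** *If $e\in\mathcal H^k$ vanishes near the initial time, there is a solution with zero initial datum and $\|w\|_{\mathcal H^{k+1}}\lesssim\|e\|_{\mathcal H^k}$.*

*Proof.* This is the variational problem in the space of $H^1$ sections which are real inside the obstacles. Use Galerkin approximation and test with $\partial_tw$. Since $\operatorname{Re}B>0$, this bounds $\partial_tw$ in $L^2$ and $w$ in $L^\infty H^1$. Differentiation in time gives the higher time derivatives. Spatial derivatives follow from elliptic regularity, because $w_2$ solves a Dirichlet problem and $w_1$ solves a Poisson equation across a smooth interface. ∎

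**Lemma 3.2 (Inner phase).** *After an arbitrarily small smooth perturbation of $v$ preserving the hypotheses, there is a smooth real solution $\theta^{\rm in}$ of $a\partial_t\theta=\Delta\theta$ on $0\le\xi\le\xi_0+3$ with the same Cauchy data as $\theta^{\rm out}$ at $\xi=0$.*

*Proof.* Lift an obstacle to the plane. Let $S$ be the space-time surface $\xi=0$, and let $\mathcal A$ be the region $0\le\xi\le\xi_0+3$. We claim that the Cauchy data of solutions defined near $\mathcal A$ are dense in $C^\infty(S)^2$.

Otherwise a non-zero sum $\nu$ of a single and a double layer on $S$ annihilates all these solutions, and in particular all heat kernels with pole outside $\mathcal A$. The backward heat potential of $\nu$ then vanishes outside $\mathcal A$. By spatial analyticity it is supported in $S$. But $S$ is non-characteristic, so the heat operator maps a non-zero distribution supported in $S$ to one of transversal order at least two. This contradicts the form of $\nu$.

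Approximate the Cauchy data of $\theta^{\rm out}$ in this way, and remove the discrepancy by adding $\chi(\xi)(\delta_0(\eta,t)+\xi\delta_1(\eta,t))$. The resulting error in the inner equation is arbitrarily small in $\mathcal H^k$. After a cut-off near the initial time, Lemma 3.1 and the contraction principle remove it. The constants do not depend on the approximating solution, because the inner equation is linear. Smoothness follows by bootstrapping. ∎

From now on $v$ and $\theta^{\rm in}$ are fixed, and $\theta^{\rm in}$ is extended smoothly to $\xi<0$. Let $n$ be a large integer and $\varepsilon=1/n$. The next lemma is proved in Appendix A.

**Lemma 3.3 (Oscillating phase).** *On $-2c\le\xi\le\xi_0+3$ there is a function*
$$\theta_c=\operatorname{Re}\big(e^{ng}(A_0+\varepsilon A_1)\big)$$
*such that $a\partial_t\theta_c-\Delta\theta_c$ and all its derivatives are exponentially small in $n$. Here $A_0$ is smooth, nowhere zero and independent of $n$, and $|A_0|=1$ at $\xi=0$. Each derivative of $A_1$ is bounded uniformly in $n$.*

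We cut $\theta_c$ off in $-2c\le\xi\le-c$. Exponentially small errors are omitted below.

### 3.2. Rescaling

Fix a metric equal to $d\xi^2+d\eta^2$ on the collars, and magnify it by the factor $n$. Time is not rescaled. Until the end of Section 6.1, spatial derivatives and norms refer to this metric. On a collar put $s=n\xi$ and $y=n\eta\in\mathbb R/2\pi n\mathbb Z$.

The symbol $O(\phi)$ denotes a function which is bounded, together with each of its derivatives, by a multiple of $\phi$ independent of $n$. Let $\chi_-(s)$ equal $1$ for $s\le-2$ and $0$ for $s\ge-1$, and put $\chi_+=1-\chi_-$. Define
$$
\theta_a=\chi_-\theta^{\rm out}+\chi_+\theta^{\rm in}+\theta_c,\qquad V=|\nabla\theta_a|^2,\qquad\mathcal D_0=\varepsilon^2\rho_0\partial_t+\varepsilon\rho_0X\cdot\nabla .
$$
For $s\ge-3$ we have $V=e^{2s}|A_0|^2(1+O(\varepsilon))$.

**Lemma 3.4 (Eikonal coordinate).** *There is a function $\varrho$, equal to $s$ for $s\le-2$, such that*
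$$\varrho=s+O(\varepsilon(1+|s|)),\qquad\nabla\varrho=(1,0)+O(\varepsilon),\qquad|\nabla e^\varrho|^2=V\ \text{ for }s\ge-1 .$$

*Proof.* Substitute $\varrho=s+\log|A_0|+\varepsilon h$ and solve for $\partial_sh$. The equation becomes
$$\partial_sh+h=O(1)+\varepsilon\Phi(s,y,t,h,\partial_yh),$$
where $\Phi$ has bounded derivatives when its last two arguments are bounded. Take $h=0$ at $s=-2$. Along characteristics, each derivative of $h$ is damped at rate $1$, while the terms of the same order coming from $\Phi$ carry the factor $\varepsilon$. A continuity argument and induction on the order give $h=O(1)$ on the whole range of $s$. Finally, multiply $\log|A_0|+\varepsilon h$ by $\chi_+$. ∎

We now use the coordinates $(\varrho,y,t)$ and write $r=e^\varrho$, $d=(1+\varrho^2)^{1/2}$. The symbol $O'(\phi)$ is used when only derivatives in $(y,t)$ are bounded.

Let $\mathcal F(\Psi)$ be the left side of (2.2) multiplied by $\varepsilon^2\rho_0|\nabla\varrho|^{-2}$. Outside the collars we use (2.1) with a corresponding factor. Define $L$ on a collar as the sum of three terms:

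- the operator $|\nabla\varrho|^{-2}(B\mathcal D_0-\Delta)$, with derivatives in $(s,y,t)$;
- the potential $w\mapsto-ir^2w_2$, cut off for $\varrho\le-cn$;
- $\chi_-$ times the linearisation at $\Psi^{\rm out}$ of the nonlinear term of $\mathcal F$.

Outside the collars, $L$ is the linearisation at $v$. For $\varrho>-cn$, in the new coordinates,
$$
Lw=B\mathcal Dw-\operatorname{div}(\mathfrak a\nabla w)-ir^2w_2+\varepsilon\mathfrak b\cdot\nabla w+\varepsilon^2\mathfrak cw,\qquad\mathcal D=\varepsilon^2\rho\,\partial_t . \tag{3.1}
$$
The matrix $\mathfrak a$ is symmetric, $\rho>0$, and
$$
\mathfrak a^{11}=1,\quad\mathfrak a=\mathrm{Id}+O(\varepsilon),\quad\rho^{\pm1},\mathfrak b,\mathfrak c=O(1),\quad\nabla\rho=O(\varepsilon). \tag{3.2}
$$
For $\varrho\le-2$ we also have $\mathfrak a=\mathrm{Id}$ and $\nabla\mathfrak b=O(\varepsilon)$.

Let $\mathbf v$ be the vector field $2|\nabla\varrho|^{-2}\nabla\theta_a$, expressed in the new coordinates. Since $\Delta\theta_a=a\mathcal D_0\theta_a=O(\varepsilon r)$ inside the obstacle,
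$$
\mathbf v=O(r),\qquad\operatorname{div}\mathbf v=O(\varepsilon r)\qquad(\varrho\ge0). \tag{3.3}
$$

### 3.3. The normal corrector

**Lemma 3.5 (Approximate solution).** *There is $\Psi_a=\theta_a+iz_a$, equal to $\Psi^{\rm out}$ for $\xi\le-2c$, with the following properties. For $\varrho\le0$,*
$$z_a=\chi_-z^{\rm out}+O(\varepsilon d^Cr),\qquad\mathcal F(\Psi_a)=O(\varepsilon^2d^Cr).$$
*For $\varrho\ge0$,*
$$
\begin{gathered}
z_a=O'(\varepsilon r^{-1/2}),\qquad\nabla z_a=O'(\varepsilon r^{1/2}),\\
\operatorname{Re}\mathcal F(\Psi_a)=\operatorname{div}O'(\varepsilon^2)+O'(\varepsilon^2r^{-1/2}+\varepsilon^3),\\
\operatorname{Im}\mathcal F(\Psi_a)=O'(\varepsilon^2d^Cr^{-1/2}+\varepsilon^3r^{1/2}).
\end{gathered}
$$

*Proof.* **Step 1. The leading error.** In the variables $(s,y)$, the imaginary part of the equation is
$$a\mathcal D_0z-b\mathcal D_0\theta-\Delta z-\tanh z\,(|\nabla\theta|^2-|\nabla z|^2)=0 .$$
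Put $z_0=-b\chi_+\mathcal D_0\theta_a/V=O(\varepsilon/r)$, and insert $\theta=\theta_a$ and $z=\chi_-z^{\rm out}+z_0$. For $s\ge-1$ the error is $-\Delta z_0+O(\varepsilon^2/r)$. For $s\le-2$ it is
$$-b\mathcal D_0\theta_c-z^{\rm out}|\nabla\theta_c|^2+O(\varepsilon^2d^Cr).$$
In between, the cut-offs add terms of size $O(\varepsilon)$. Now
$$\mathcal D_0\theta_c=\varepsilon\operatorname{Re}\big(\rho_0(X^\xi+iX^\eta)A_0e^{s+iy}\big)+O(\varepsilon^2r),\qquad z^{\rm out}=\varepsilon s\,\partial_\xi z^{\rm out}|_{\xi=0}+O(\varepsilon^2d^2).$$
Freezing the smooth coefficients at $\xi=0$, we can write the error as $\varepsilon S(\varrho,y,\varepsilon y,t)+O(\varepsilon^2d^Ce^{-|\varrho|})$, where
$$S(\varrho,y,\eta,t)=S_0(\varrho,\eta,t)+\operatorname{Re}\big(S_1(\varrho,\eta,t)e^{iy}\big),\qquad S_j=O(de^{-|\varrho|}).$$

**Step 2. The cell problem.** Let $J_j,Y_j$ be the Bessel functions. Put $\varrho_0=-\infty$, $\varrho_1=0$ and
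$$Z_j=\frac\pi2\Big(Y_j(r)\int_{-\infty}^\varrho J_jS_j\,d\varrho'-J_j(r)\int_{\varrho_j}^\varrho Y_jS_j\,d\varrho'\Big).$$
Then $Z=Z_0+\operatorname{Re}(Z_1e^{iy})$ solves $Z_{\varrho\varrho}+Z_{yy}+r^2Z=S$, with $(\eta,t)$ as parameters. For $\varrho\le0$ we have $Z=O(d^Cr)$. For $\varrho\ge0$ we have $Z=O'(r^{-1/2})$ and $Z_\varrho=O'(r^{1/2})$.

**Step 3. Transport.** By (3.1), for some $\kappa=O(1)$,
$$-\operatorname{Im}L(iz)=z_{\varrho\varrho}+2\mathfrak a^{12}z_{\varrho y}+\varepsilon\kappa z_\varrho+z_{yy}+r^2z+O(\varepsilon)\cdot(z,z_y,z_{yy},z_t).$$
Let $Y=\partial_\varrho+\mathfrak a^{12}\partial_y$. Solve $Yy_0=0$ and $2Y\Gamma+\varepsilon\kappa\Gamma=0$, with $y_0=y$ and $\Gamma=1$ at $\varrho=0$. The range of $\varrho$ has length $O(n)$. Gronwall's inequality therefore shows that $y_0-y$ and $\Gamma-1$ are $O(\varepsilon d)$, and that their $\varrho$-derivatives are $O(\varepsilon)$.

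Set $z_1=\varepsilon\Gamma Z(\varrho,y_0,\varepsilon y_0,t)$, cut off like $\theta_c$. The transport equations cancel every term containing exactly one $\varrho$-derivative of $Z$. Hence $\operatorname{Im}L(iz_1)+\varepsilon S$ is $O(\varepsilon^2d^Cr)$ for $\varrho\le0$, and $O'(\varepsilon^2d^Cr^{-1/2})$ for $\varrho\ge0$.

**Step 4. Conclusion.** Take $z_a=\chi_-z^{\rm out}+z_0+z_1$. The cubic terms in the imaginary part are $O'(\varepsilon^3r^{1/2})$ for $\varrho\ge0$. This gives the bounds on $\operatorname{Im}\mathcal F$.

Inside the obstacle, the real part is $b|\nabla\varrho|^{-2}\mathcal D_0z_a+\mathbf v\cdot\nabla\log\cosh z_a$. Write both terms in divergence form and use (3.3). Outside, the bound follows from $z^{\rm out}=O(\varepsilon d)$, $\nabla\Psi^{\rm out}=O(\varepsilon)$ and $\theta^{\rm in}-\theta^{\rm out}=O(\varepsilon^2d^2)$. ∎

## 4. The Morawetz estimate for the linearised system

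We work on the cylinder $\mathcal C=\{-cn<\varrho<(\xi_0+2)n\}$. We make the coefficients periodic in time by composing them with a smooth periodic function which is the identity near $I$.

The norm $\|\cdot\|$ is that of $L^2(\mathcal C)$, and $\|\cdot\|_-$ is the norm on $\varrho\le0$. The norm on a slice of constant $\varrho$ is $\|\cdot\|_\varrho$. Let $W_j=\{j\le\varrho\le j+1\}$ for $j\ge0$. For $\psi=p+iq$, define
$$
\begin{gathered}
H=\varepsilon^2\big\||\partial_t|^{1/2}\psi\big\|^2,\qquad M(q)^2=\sup_j\int_{W_j}\big(rq^2+r^{-1}|\nabla q|^2\big),\\
\|\psi\|_E^2=\varepsilon^2\|\psi\|^2+H+\|\nabla p\|^2+\|\nabla q\|_-^2+M(q)^2,\\
\|\psi\|_N=\varepsilon\|\psi\|+\|rq\|_-+\sup_j\|r^{1/2}q\|_{L^2(W_j)} .
\end{gathered}
$$
The dual norms are denoted by $E^*$ and $N^*$. Hardy's inequality gives $\|q/d\|_-\lesssim\|\psi\|_E$, and hence $\|\psi\|_N\lesssim\|\psi\|_E$.

We consider operators
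$$
\mathcal L\psi=B\mathcal D\psi-\operatorname{div}(\mathfrak a\nabla\psi)-ir^2q+\mathcal E\psi,\qquad\mathcal E\psi=\varepsilon\operatorname{div}(T\psi)+\varepsilon T'\cdot\nabla\psi+\varepsilon^2T''\psi . \tag{4.1}
$$
Here $\rho$ and $\mathfrak a$ satisfy (3.2), and $T,T',T''$ are uniformly bounded families, indexed by $\varrho$, of real-linear operators on the slices. We require the commutators of $T$ and $T'$ with $\partial_\varrho$ and $\partial_y$ to have norm at most $C(\varepsilon+1_{\varrho\ge-2})$. This class is closed under adjoints, up to reversing time and the sign of $b$.

Let $\Lambda_0=(1-\partial_y^2-\partial_t^2)^{1/2}$ and $\Lambda=\Lambda_0^{10}$. Then $\Lambda L\Lambda^{-1}$ belongs to the class. Indeed, $[\Lambda,\rho]\Lambda^{-1}$ and $\varepsilon^{-1}[\Lambda,\mathfrak a]\Lambda^{-1}$ have order $-1$ in $(y,t)$. Since $\mathfrak a^{11}=1$, every commutator with a principal term contains a derivative in $y$ or $t$, which this order absorbs.

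Throughout this section, $\psi$ has compact support in $\varrho$ and $n$ is large.

**Lemma 4.1 (Energy estimates).** *Let $\mathcal R=\partial_t\Lambda_0^{-1}$. For every $\delta>0$,*
$$
\begin{aligned}
H+\|\nabla p\|^2\le{}&C_0\big(|\langle\mathcal L\psi,\mathcal R\psi\rangle|+|\langle\mathcal L\psi,p\rangle|\big)+C_0\varepsilon\int_{\varrho\ge0}\|q\|_\varrho\|\nabla q\|_\varrho\,d\varrho\\
&+\delta\big(\|\nabla q\|_-^2+\|q\|^2_{L^2(\varrho\ge-2)}\big)+C_\delta\varepsilon^2\|\psi\|^2 .
\end{aligned}\tag{4.2}
$$
*Moreover,*
$$\|\psi\|_E\lesssim\|\psi\|_N+\|\mathcal L\psi\|_{E^*}. \tag{4.3}$$

*Proof.* The operator $\mathcal R$ is real, bounded and skew-adjoint. In $\langle\mathcal L\psi,\mathcal R\psi\rangle$, the potential and $\partial_\varrho^2$ therefore contribute nothing. The other second-order terms reduce to commutators $[\mathcal R,\mathfrak a]$, and are bounded by
$$C\varepsilon\int\big(\|p\|_\varrho\|\nabla p\|_\varrho+\|q\|_\varrho\|\nabla q\|_\varrho\big)\,d\varrho .$$
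The time derivative contributes $a\varepsilon^2\int\rho\,|\partial_t\Lambda_0^{-1/2}\psi|^2$, up to $C\varepsilon^2\|\psi\|^2$. This controls $H$ up to $C\varepsilon^2\int\|\psi\|_\varrho(\|\psi\|_\varrho+\|\psi_y\|_\varrho)\,d\varrho$.

Next, $\langle\mathcal L\psi,p\rangle$ controls $\|\nabla p\|^2$, because $|\langle\mathcal Dq,p\rangle|\lesssim H+\varepsilon^2\|\psi\|^2$.

In both pairings, integrate by parts in the off-diagonal entries of $\mathcal E$ so that the derivative falls on $p$. The contribution of $\mathcal E$ is then at most a multiple of
$$\varepsilon\int\big(\|p\|_\varrho\|\nabla p\|_\varrho+\|q\|_\varrho\|\nabla q\|_\varrho+\|q\|_\varrho\|\nabla p\|_\varrho+1_{\varrho\ge-2}\|p\|_\varrho\|q\|_\varrho\big)d\varrho+\varepsilon^2\|\psi\|^2 .$$
Young's inequality gives (4.2).

For (4.3), test with $i\phi q$. First let $\phi$ be the square of a cut-off equal to $1$ for $\varrho\le0$ and to $0$ for $\varrho\ge1$. Then let $\phi$ be $r^{-1}$ times the square of a cut-off adapted to $W_j$. This gives
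$$\|\nabla q\|_-^2+M(q)^2\lesssim H+\big(\|\psi\|_N+\|\mathcal L\psi\|_{E^*}\big)\|\psi\|_E .$$
There are $O(n)$ windows $W_j$, so the integral in (4.2), with its factor $\varepsilon$, is at most $C\|\psi\|_N\|\psi\|_E$. Taking $\delta$ small proves (4.3). ∎

**Lemma 4.2 (Morawetz estimate).** *We have*
$$\|\psi\|_E\lesssim\|\mathcal L\psi\|_{N^*}+\varepsilon\|\psi\| .$$

*Proof.* We choose $R$ large, then $\lambda$ large, and then $n$ large. Constants $C_0$ may depend on $R$ but not on $\lambda$.

**Step 1. The weights.** Fix a smooth function $\chi$ which vanishes on $(-\infty,-1]$ and is constant on $[2,\infty)$, with $0\le\chi'\le\frac14$ and $\chi'>0$ on $[0,1]$. For an integer $j\ge j_0:=\lceil2+\log R\rceil$, put
$$
\beta=e^{\lambda\varepsilon\varrho}\,\frac{1+\chi(\varrho-j)}{1+r/R},\qquad\mu=\int_\varrho^\infty\beta,\qquad\sigma=1+\frac{\beta'}\beta=\frac1{1+r/R}+\lambda\varepsilon+\frac{\chi'}{1+\chi}.
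$$
Then $\lambda\varepsilon\le\sigma\le\frac32$, $\beta\le C_0$, $\beta\le C_0\mu$ and $\beta\le C_\lambda\sigma$. Also $\mu\le C_0\beta$ for $\varrho\ge-2$, and $\mu\le C_\lambda n\beta$ for $\varrho\le0$. Define
$$\mathcal M=\int\beta\big(\sigma q_\varrho^2+\sigma r^2q^2+q_y^2\big)+\int\mu|\mathcal D\psi|^2 .$$

**Step 2. The main terms.** Pair $\mathcal L\psi$ with
$$a\mu\,\mathcal D\psi+i\beta\big(q_\varrho+\tfrac12q\big).$$
The time derivatives give $a^2\int\mu|\mathcal D\psi|^2$. Integration by parts gives
$$
\int(-\Delta q-r^2q)\,\beta\big(q_\varrho+\tfrac12q\big)=\int\beta\Big(\frac\sigma2\big(q_\varrho^2+r^2q^2\big)+\Big(1-\frac\sigma2\Big)q_y^2\Big)-\frac14\int\beta''q^2 .
$$
The term $a\beta q_\varrho\mathcal Dq$ arises from the time derivative. It cancels exactly against the term $a\mu'q_\varrho\mathcal Dq$, which arises from $-q_{\varrho\varrho}$, because $\mu'=-\beta$.

With an absolute constant $C$,
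$$|\beta''|+\beta'^2/\beta\le C\beta\big(\min(1,r/R)+1_{|\varrho-j|\le2}+\lambda^2\varepsilon^2\big).$$
For $r\ge1$, the first two terms in the bracket are at most $CR^{-1}\sigma r^2$. For $r\le1$, use
$$\int_{\varrho\le0}rq^2\lesssim\int_{\varrho\le0}\big(r^{1/2}q_\varrho^2+r^2q^2\big).$$
Thus, for large $R$, the term containing $\beta''$ is absorbed up to $C_\lambda\varepsilon^2\|q\|^2$.

**Step 3. The coupling terms.** Apart from $\frac a2\int\beta q\,\mathcal Dq$, which is at most $C_0\varepsilon^2\|q\|^2$, these are
$$-a\int\beta(\mathfrak a\nabla p)^1\,\mathcal Dp\qquad\text{and}\qquad-b\int\beta\,\mathcal Dp\,\big(q_\varrho+\tfrac12q\big).$$
In the second we use the identity
$$\int\beta\rho\,p_tq_\varrho=\int\beta\rho\,p_\varrho q_t-\int(\beta\rho)_\varrho\,p_tq+\int\beta\rho_t\,p_\varrho q .$$
Since $\beta^2\le C_0\mu$, both terms are bounded by a small multiple of $\int\mu|\mathcal D\psi|^2$ plus $C_0(H+\|\nabla p\|^2+\varepsilon^2\|\psi\|^2)$.

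**Step 4. The lower-order terms.** The terms involving $\mathfrak a-\mathrm{Id}$, or derivatives of $\mathfrak a$ and $\rho$, are at most
$$C_0\int\Big(\varepsilon\beta|\nabla q|^2+\varepsilon\frac{\beta'^2}\beta q^2+\varepsilon\mu|\nabla\psi||\mathcal D\psi|+\varepsilon^2\mu\big(|\nabla\psi|^2+r^2q^2\big)\Big).$$
The first is absorbed by $\mathcal M$ when $\lambda$ is large, since $\sigma\ge\lambda\varepsilon$. The others are absorbed when $n$ is large, up to $\|\nabla p\|^2+C_\lambda\varepsilon^2\|\psi\|^2$. Here we use that $\sigma\ge\frac12$ for $\varrho\le0$. Next,
$$\|\mathcal E\psi\|_\varrho\lesssim\varepsilon\|\nabla\psi\|_\varrho+\varepsilon(\varepsilon+1_{\varrho\ge-2})\|\psi\|_\varrho .$$
So $\int\mu|\mathcal E\psi|^2$ is handled in the same way. The pairing of $\mathcal E\psi$ with $i\beta(q_\varrho+\frac12q)$ is at most
$$C_0\varepsilon\int\beta|\nabla q|^2+\|\nabla p\|^2+\delta\int\beta^2\big(|\nabla q|^2+1_{\varrho\ge-2}\,q^2\big)+C_\delta\varepsilon^2\|\psi\|^2 .$$
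The third term is absorbed for a small $\delta$ depending on $\lambda$.

**Step 5. Conclusion.** Write $f=\mathcal L\psi$. The definition of $N^*$ gives
$$\int\mu|f|^2\le C_\lambda\|f\|_{N^*}^2,\qquad\int\beta|f_2|\big(|q_\varrho|+|q|\big)\le C_\lambda\|f\|_{N^*}\|\psi\|_E .$$
Therefore
$$\mathcal M\le C_0\big(H+\|\nabla p\|^2\big)+C_\lambda\big(\|f\|_{N^*}^2+\|f\|_{N^*}\|\psi\|_E+\varepsilon^2\|\psi\|^2\big).$$
Insert (4.2). Its integral term is at most $C_0\mathcal M/\lambda$, and its $\delta$-term is at most $\delta C_\lambda\mathcal M$. Both are absorbed.

Finally, $C_\lambda\mathcal M$ controls $\|\nabla q\|_-^2$, and it controls the integral in the definition of $M(q)$ over $W_j$ and over each $W_k$ with $k<j_0$. Take the supremum over $j$ and use (4.2) once more. ∎

## 5. Solvability of the linearised system

Let $\mathcal Q$ be the space-time domain obtained by deleting the sets $\{\varrho\ge\xi_0n\}$. Let $\mathcal Q_+$ be its part where $\varrho\ge0$, and let $\mathcal Q_-$ be the rest. The symbol $\partial^\kappa$ denotes arbitrary space-time derivatives on $\mathcal Q_-$, but only derivatives in $(y,t)$ on $\mathcal Q_+$. Put
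$$[h]=\Big(\sum_j\sup_{W_j}|h|^2\Big)^{1/2}.$$
For $w\in L^2H^1(\mathcal Q)$, define
$$
\begin{aligned}
\|w\|_X={}&\sum_{|\kappa|\le10}\Big(\varepsilon\|\partial^\kappa w\|+\|\nabla\partial^\kappa w\|_{L^2(\mathcal Q_-)}+\|\nabla\partial^\kappa w_1\|_{L^2(\mathcal Q_+)}+\|d^{-1}\partial^\kappa w_2\|_-+M(\partial^\kappa w_2)\Big)\\
&+\sum_{|\kappa|\le5}\Big(\sup_{\mathcal Q_+}\big(r^{1/2}|\partial^\kappa w_2|+r^{-1/2}|\nabla\partial^\kappa w_2|\big)+[\nabla\partial^\kappa w_1]\Big).
\end{aligned}
$$
Here $\|\cdot\|_-$ is taken over the collars.

Sources are written as $f=h_0+\operatorname{div}G+ih_1$, where $G$ and $h_1$ are real, $G$ is supported in $\mathcal Q_+$, and $h_1$ is supported in the collars. The norm $\|f\|_Y$ is the infimum, over such decompositions, of
$$
\sum_{|\kappa|\le10}\Big(n^{1/2}\|\partial^\kappa h_0\|_{L^2_tL^{4/3}_x}+\|\partial^\kappa G\|+\|d\,\partial^\kappa h_1\|_-+\sum_j\|r^{-1/2}\partial^\kappa h_1\|_{L^2(W_j)}\Big)+\sum_{|\kappa|\le5}[\partial^\kappa G].
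$$
The surface has area $O(n^2)$, and a strip of unit width in $\varrho$ has area $O(n)$. Consequently, Lemma 3.5 gives
$$\|\mathcal F(\Psi_a)\|_Y\lesssim\varepsilon^{3/4}. \tag{5.1}$$
Here, and below, a term $\operatorname{div}G$ given for $\varrho\ge0$ is first split by a cut-off in $0\le\varrho\le1$.

**Proposition 5.1 (Uniform solvability).** *For large $n$ and every $f\in Y$, there is $w\in X$ with $Lw=f$ in $\mathcal Q$ and $\|w\|_X\le C\|f\|_Y$. The constant $C$ does not depend on $n$.*

No initial or boundary condition is imposed.

*Proof.* By iteration, it suffices to solve the equation with an error of $Y$-norm at most $C\varepsilon^{1/2}\|f\|_Y$. Normalise $\|f\|_Y=1$. Extend $f$ to a larger time interval by a higher-order reflection and a cut-off, and extend its three components by zero to $\varrho\ge\xi_0n$.

**Step 1. The collars.** Let $f^\flat$ be $f$ multiplied by a cut-off in $\varepsilon\varrho$, which equals $1$ for $\varrho\ge-cn/4$ and $0$ for $\varrho\le-cn/2$. The Gagliardo–Nirenberg inequality gives $\|\psi\|_{L^2_tL^4_x}\lesssim n^{1/2}\|\psi\|_E$. Together with Hardy's inequality, this shows that $\|\Lambda f^\flat\|_{E^*}\lesssim1$.

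In the variables $(\varepsilon\varrho,\varepsilon y,t)$, the $E$-norm controls the $L^2_tH^1_x\cap H^{1/2}_tL^2_x$ norms of $p$ and of $q$ cut off to $\varrho\le1$. The rest of $q$ has $L^2$ norm at most $C\varepsilon\|\psi\|_E$ in these variables. Hence, for any $\delta>0$ and large $n$,
$$\varepsilon\|\psi\|\le\delta\|\psi\|_E+\varepsilon\|\mathsf P\psi\|,$$
where $\mathsf P$ projects onto a fixed finite-dimensional space of trigonometric polynomials in these variables.

Apply Lemma 4.2 to the adjoint of $\mathcal L=\Lambda L\Lambda^{-1}$. The Hahn–Banach theorem gives $W$, and an element $e$ of that finite-dimensional space, with
$$\mathcal LW=\Lambda f^\flat+\varepsilon^2e,\qquad\|W\|_N+\sup|e|\lesssim1 .$$
For a cut-off $\chi(\varepsilon\varrho)$, we have $\|[\mathcal L,\chi]W\|_{E^*}\lesssim\|W\|_N$. Local parabolic regularity allows us to apply (4.3) to $\chi W$, so $\|\chi W\|_E\lesssim1$.

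Thus $w=\Lambda^{-1}W$ solves $Lw=f^\flat+\varepsilon^2\Lambda^{-1}e$. Its derivatives in $(y,t)$ of order at most $10$ are bounded in $E$, away from the ends of $\mathcal C$.

**Step 2. The remaining parts of the norm.** For $\varrho<0$, solve the equation for $w_{\varrho\varrho}$. Induction on the number of $\varrho$-derivatives, together with $W^{1,4/3}\subset L^2$, gives the normal derivatives in the $X$-norm.

For $\varrho\ge0$ and $|\kappa|\le5$, the function $z=\partial^\kappa w_2$ satisfies $z_{\varrho\varrho}+r^2z=\mathfrak r$. The right side contains the source, terms with at most two further derivatives in $(y,t)$, and terms $O(\varepsilon)\nabla w$ with at most one such further derivative. The quantity $\mathfrak e=rz^2+z_\varrho^2/r$ satisfies
$$|\mathfrak e_\varrho|\le\mathfrak e+2\mathfrak e^{1/2}r^{-1/2}|\mathfrak r| .$$
Integrate this over one window and use the Sobolev embedding in $(y,t)$. This gives the pointwise bounds on $w_2$, using at most nine tangential derivatives.

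In the real part of the equation, write the term $O(\varepsilon)\partial_\varrho w_2$ in divergence form. The equation then expresses
$$\partial_\varrho\big(\partial_\varrho w_1+G^1+O(\varepsilon)w_2\big)$$
through $h_0$, $\varepsilon^2\Lambda^{-1}e$, and tangential derivatives of $\nabla w_1$, $G$ and $\varepsilon w$. Apply $\partial^\kappa$ and the same embedding on each window, and sum the squares. This bounds $[\nabla\partial^\kappa w_1]$.

**Step 3. The exterior.** Cut $w$ off in $-3cn/4\le\varrho\le-cn/2$. The source still to be removed has the form $f'+\varepsilon^2e'$. Here $f'$ is bounded in $Y$ and vanishes for $\varrho\ge-cn/4$, while $e'$ is uniformly smooth in the unmagnified variables.

In the unmagnified variables, $f'$ corresponds to a source whose derivatives $(\varepsilon\nabla)^j\partial_t^l$, $j+l\le10$, are bounded in $L^2L^{4/3}\subset L^2H^{-1}$. Extend the linearisation at $v$ smoothly over the obstacles, and solve forward in time with this source. The usual energy estimate, commuted with $\varepsilon\nabla$ and $\partial_t$, bounds the same derivatives of the solution in $L^2H^1$.

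Cut this solution off in $-cn/8\le\varrho\le-cn/16$. It is then bounded in $X$. The source vanishes near the cut-off region, so the commutator is uniformly smooth and can be added to $e'$. The potential contributes an exponentially small error.

**Step 4. Smooth sources.** Replacing $\varepsilon\varrho$ by $\xi$ in $e'$ changes it by $O(\varepsilon)$. Solve the transmission problem of Lemma 3.1 with the corresponding source, cut off before the initial time of $I$. Denote the two pieces of the solution by $\varphi^{\rm out}$ and $\varphi^{\rm in}$, extend the latter as a real function, and put
$$\varphi=\chi_-\varphi^{\rm out}+\chi_+\varphi^{\rm in}.$$
Then $\|\varphi\|_X\lesssim1$. By the transmission conditions, $L\varphi-\varepsilon^2e'$ consists of:

- an imaginary term $O(\varepsilon dr^2)$ on $\varrho\le0$;
- a term $O(\varepsilon^2)$ on $-2\le\varrho\le1$;
- an imaginary term $O(\varepsilon^2)$ and a real term $O(\varepsilon^3)$ on $\varrho\ge0$.

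Put the imaginary terms in $h_1$ and the others in $h_0$. Their total $Y$-norm is at most $C\varepsilon^{1/2}$. ∎

## 6. Fixed point arguments and proofs of main results

### 6.1. Moving obstacles

*Proof of Proposition 3.1.* Write $\mathcal F(\Psi_a+w)=\mathcal F(\Psi_a)+Lw+\mathcal N(w)$. We claim that, on the ball $\|w\|_X\le\nu$ with $\varepsilon\le\nu\le\varepsilon^{2/3}$, the map $\mathcal N:X\to Y$ has Lipschitz constant at most
$$C\big(\varepsilon^{1/4}+n^{1/2}\nu+n\nu^2\big). \tag{6.1}$$
In each differentiated product, at most one factor carries more than five derivatives.

**Step 1. The region $\mathcal Q_-$.** Here we put everything in $h_0$. The linear part of $\mathcal N$ consists of coefficients $O(\varepsilon d^Cr)$ multiplying $w_2$ or $\nabla w$. These coefficients have $L^4_x$ norm at most $C\varepsilon n^{1/4}$, which gives the first term in (6.1).

Equation (2.2) depends on $\theta$ only through its derivatives. Hence each other term is a product of two factors among $\nabla w$, $\varepsilon w$ and $rw_2$, multiplied by a bounded smooth function of $w$. These factors are bounded by $C\|w\|_X$ in $L^2$ with ten derivatives, and in $L^\infty_tL^4_x$ with five. The function $w$ itself is bounded by $Cn^{1/2}\|w\|_X$ in $L^2_tL^4_x$ with ten derivatives, and in $L^\infty$ with five. Hölder's inequality gives the other two terms in (6.1).

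**Step 2. The region $\mathcal Q_+$.** Put $z=z_a+w_2$, and take scalar products of gradients with respect to $\mathfrak a$. Then
$$
\begin{aligned}
\operatorname{Re}\mathcal N={}&\mathbf v\cdot\nabla(\log\cosh z-\log\cosh z_a)+2\tanh z\,\nabla z\cdot\nabla w_1,\\
\operatorname{Im}\mathcal N={}&-r^2(\tanh z-\tanh z_a-w_2)-\tanh z\,\big(\mathbf v\cdot\nabla w_1+|\nabla w_1|^2\big)\\
&+\tanh z\,|\nabla z|^2-\tanh z_a\,|\nabla z_a|^2 .
\end{aligned}
$$
Let $U$ stand for any of $r^{1/2}w_2$, $r^{-1/2}\nabla w_2$, $r^{1/2}z_a$ and $r^{-1/2}\nabla z_a$. The last two are $O'(\varepsilon)$. By (3.3), we can decompose $\mathcal N$ so that, up to bounded smooth factors:

- $G$ consists of terms $UU$;
- $h_0$ consists of terms $\varepsilon UU$ and $UU\nabla w_1$;
- $r^{-1/2}h_1$ consists of terms $UUU$, $U\nabla w_1$ and $r^{-1}U|\nabla w_1|^2$.

Every term contains at least one factor coming from $w$.

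Over the windows, the $X$-norm controls such a factor $U$ in $\ell^\infty L^2$ with ten derivatives, and in $L^\infty$ with five. It controls $\nabla w_1$ in $L^2$ with ten derivatives, and in $\ell^2L^\infty$ with five. There are $O(n)$ windows, and $\|h_0\|_{L^{4/3}_x}\lesssim n^{1/2}\|h_0\|_{L^2_x}$. So the quadratic terms have Lipschitz constant at most $Cn^{1/2}\nu$, and the cubic terms at most $Cn\nu^2$. This proves (6.1).

**Step 3. Iteration.** Use Proposition 5.1 to solve $Lw^0=-\mathcal F(\Psi_a)$. Then solve successively
$$L(w^{k+1}-w^k)=\mathcal N(w^{k-1})-\mathcal N(w^k),\qquad w^{-1}=0 .$$
By (5.1) and (6.1), the sequence converges to a solution of $\mathcal F(\Psi_a+w)=0$ with $\|w\|_X\lesssim\varepsilon^{3/4}$.

Its gradient is bounded, so it is smooth in the interior of $\mathcal Q$. It defines a free map on $(\mathbb T^2\setminus K)\times I'$. On $\mathcal Q_-$ we have $|w|\lesssim\varepsilon^{1/4}$. At a fixed distance from the obstacles, $\Psi_a-\Psi^{\rm out}$ is exponentially small. Property (R) completes the proof. ∎

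### 6.2. Controllability along strips

For smooth maps $v,v':\mathbb T^2\to\mathbb S^2$, write $v\rightsquigarrow v'$ if trajectories of arbitrarily short duration start at $v$ and end arbitrarily close to $v'$ in $C^2$. By Lemma 2.2, this relation is transitive.

Let $\Omega\subset\mathbb T^2$ be open. A *strip* for $v$ is an embedding $P:[0,1]\times J\to\mathbb T^2$, where $J$ is a compact interval, with the following property. For some fixed axis, $v\circ P$ avoids the poles and $v(P(\sigma,y))$ has longitude $y$. It is an *$\Omega$-strip* if its *base* $P(\{0\}\times J)$ lies in $\Omega$. By the implicit function theorem, a strip can be slightly enlarged, and it persists under $C^1$-small perturbations of $v$.

A smooth path $(v_s)_{0\le s\le1}$ is *$\Omega$-admissible* if there is a smooth family of $\Omega$-strips $P_s$ for $v_s$, with a common axis and interval, such that $v_s=v_0$ outside a compact subset of $\{(x,s):x\in\operatorname{int}P_s\}$. We identify a strip with its image.

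**Proposition 6.1 (Control along a strip).** *If $(v_s)$ is $\omega$-admissible, then $v_0\rightsquigarrow v_1$ and $v_1\rightsquigarrow v_0$.*

*Proof.* It suffices to prove the first relation. Indeed, in the argument below we need only that $v_s=v_0$ outside a compact part of the strips, and the second relation is obtained in the same way whenever $v_s=v_1$ outside such a set. In general, subdivide $[0,1]$ into short intervals, on each of which the path is constant in $s$ outside one compact subset of all the strips concerned, and use transitivity.

**Step 1. A reference map.** Let $T$ be small, and let $m^0$ be the free solution starting at $v_0$. Choose a smooth function $s(t)$ which equals $0$ for $t\le T/4$ and $1$ for $t\ge T/3$. Put
$$m^*=\Pi\big(v_{s(t)}+m^0(t)-v_0\big).$$
The field $u[m^*]$ is supported inside the strips. For $t\ge T/3$ it is bounded in every $C^k(\mathbb T^2)$, uniformly in $T$. Switch this field off smoothly between $T/3$ and $T/2$, and redefine $m^*$ after $T/3$ as the corresponding solution.

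As $T\to0$, $m^*(t)-v_{s(t)}$ tends uniformly to zero in $C^2$. Hence $m^*(t)$ has $\omega$-strips containing the support of its field. We shorten them for $t$ near $0$ and $T$, so that they then lie in $\omega$.

Fix $T$. By isotopy extension, the strips are the images of a fixed rectangle $R=[0,1]\times J$ under diffeomorphisms $\Phi_t$ of $\mathbb T^2$. Pull the equation back by $\Phi_t$, and use (2.1) centred at $m^*$. Near $R$ we take Mercator charts about the given axis, so that $w_1$ is the change in longitude.

**Step 2. A comb of obstacles.** Let $\ell$ be small. For $y_j\in\ell\mathbb Z\cap J$, let $O_j$ be the $\ell/4$-neighbourhood of $[0,1]\times\{y_j\}$, with its ends smoothed at scale $\ell$.

On the complement of the $O_j$, choose a real function $\vartheta$ supported within $2\ell$ of $R$, with
$$\vartheta=y_j-y\ \text{ on }\partial O_j,\qquad|\nabla^k\vartheta|\lesssim\ell^{1-k}.$$
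We take $\vartheta$ affine in $y$ between consecutive obstacles, except within $O(\ell)$ of $\partial R$.

We seek $w=\vartheta+w'$ with $w'=0$ on the $\partial O_j$. The resulting map sends $\partial O_j$ into the meridian of longitude $y_j$. The equation is
$$\mathcal Pw'=h+Q(w').$$
Here $\mathcal P$ is a linear parabolic operator whose principal part does not depend on $\ell$. Its lower-order coefficients and their time derivatives are bounded. The term $Q$ is quadratically small in $(w',\nabla w')$. The functions $h$ and $\partial_th$ are supported within $2\ell$ of $R$. They are bounded, except on a set of area $O(\ell)$ where they are at most $C/\ell$. We cut $h$ off near $t=0$.

Put $d_\ell=\ell+\operatorname{dist}(\cdot,R)$ and
$$
\begin{aligned}
\|w'\|_{\mathsf X}&=\sup\big(|w'|+d_\ell|\nabla w'|\big)+\|w'\|_{H^1_tH^1_x},\\
\|h\|_{\mathsf Y}&=\sup d_\ell^2|h|+\|d_\ell h\|_{H^1_tL^2_x}.
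\end{aligned}
$$
Then $\|h\|_{\mathsf Y}\lesssim\ell^{1/2}$.

Poincaré's inequality near $R$ and Hardy's inequality outside $R$ give $\|w'/d_\ell\|_{L^2_x}\lesssim\|w'\|_{H^1_x}$, uniformly in $\ell$. So the energy estimates for the solution of $\mathcal Pw'=h$ with zero initial datum, and for its time derivative, give
$$\|w'\|_{H^1_tH^1_x}+\|w'/d_\ell\|_{L^\infty_tL^2_x}\lesssim\|h\|_{\mathsf Y}.$$
Local parabolic estimates on cylinders of radius comparable to $d_\ell$ then yield $\|w'\|_{\mathsf X}\lesssim\|h\|_{\mathsf Y}$. The same Hardy inequality gives $\|Q(w')\|_{\mathsf Y}\lesssim\|w'\|_{\mathsf X}^2$, with the corresponding Lipschitz bound.

The contraction principle now gives a solution with $\|w'\|_{\mathsf X}\lesssim\ell^{1/2}$. It is smooth up to the boundary. It defines a map $v$ which is free outside the obstacles after an arbitrarily short initial time interval.

**Step 3. Removing the obstacles.** For fixed $\ell$, the Riemann maps onto $\Phi_t(O_j)$ with centres $\Phi_t(0,y_j)$ depend smoothly on $t$. They can be approximated in $C^\infty$ by polynomials in $(\zeta,t)$. Passing to the approximating obstacles changes $\Phi_t$ and the required boundary values arbitrarily little, so Step 2 still applies. We may therefore apply Proposition 3.1 to $v$.

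There is a compact set $K\subset\omega$, independent of $\ell$, whose interior contains all the centres, and also contains the whole comb for $t$ near $0$ and $T$. Fix two short time intervals of this kind, one in $(0,T/4)$ and one in $(T/2,T)$. By (R), the free map given by Proposition 3.1 is as close as we wish to $m^*$ in $C^2$ outside $K$ on these intervals.

Interpolate it with $m^*$ inside $\omega$ on these intervals, and use Lemma 2.1. We obtain a trajectory which is close to $m^*$ on all of $\mathbb T^2$ during the two intervals. Lemma 2.2 joins the free solution $m^0$ to this trajectory during the first interval. In the second interval the trajectory is close to $v_1$. ∎

### 6.3. Global controllability

Write $v\sim_\Omega v'$ for the equivalence relation generated by $\Omega$-admissible paths, and write $\sim$ for $\sim_\omega$. By Proposition 6.1, $v\sim v'$ implies $v\rightsquigarrow v'$.

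**Lemma 6.1 (Moving the control region).** *Suppose that $v$ and $v'$ agree on a common $\Omega$-strip $P$, and let $\Omega'\Subset\operatorname{int}P$. Then $v\sim_{\Omega'}v'$ implies $v\sim_\Omega v'$.*

*Proof.* Flow along a vector field which is parallel to $\partial_\sigma$ and compactly supported in $\operatorname{int}P$. We obtain a diffeomorphism $\psi$ with $\psi^{-1}(\Omega')\subset\Omega$. The flow preserves longitudes, so $v\sim_\Omega v\circ\psi$ and $v'\sim_\Omega v'\circ\psi$. The definition of admissibility is invariant under diffeomorphisms. Hence $v\sim_{\Omega'}v'$ gives $v\circ\psi\sim_\Omega v'\circ\psi$. ∎

Call $v$ *generic* if $dv$ vanishes nowhere and $v$ is not constant on any regular arc. A *chain* for $v$ is a sequence of strips $P_1,\dots,P_k$ such that $P_1$ has its base in $\omega$, and each $P_{l+1}$ has its base in $\operatorname{int}P_l$.

**Lemma 6.2 (Local equivalence).** *If $v$ is generic, every smooth map sufficiently $C^1$-close to $v$ is equivalent to $v$.*

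*Proof.* **Step 1. Chains reach every point.** Let $\mathcal O$ be the union of the interiors of all strips occurring in chains. It is open and contains $\omega$. Suppose that $x\in\partial\mathcal O$.

Since $dv(x)\ne0$, some longitude of $v$ is a submersion near $x$. In a flow box, a level curve of this longitude which meets $\mathcal O$ lies in $\mathcal O$, because a thin strip along it extends a chain. Thus every regular level curve through a point of $\partial\mathcal O$ lies locally in $\partial\mathcal O$.

If $dv$ had rank two at a point of $\partial\mathcal O$, two transversal families of level curves would fill an open subset of $\partial\mathcal O$. This is impossible. So $dv$ has rank one along the level curve through $x$, and its kernel is the tangent line to that curve. Then $v$ is constant on the curve, which is a contradiction. Hence $\mathcal O=\mathbb T^2$.

**Step 2. Local modifications.** Given $x$, choose a shortest chain with $x\in\operatorname{int}P_k$. Since strips can be enlarged, $P_1,\dots,P_{k-1}$ do not contain $x$. Choose a neighbourhood $N_x\Subset\operatorname{int}P_k$ of $x$ whose closure misses these strips.

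Let $v',v''$ be $C^1$-close to $v$ and equal outside $N_x$. The path $\Pi((1-s)v'+sv'')$ is admissible, with strips close to $P_k$. The first $k-1$ strips of the chain persist, and can be taken the same for $v'$ and $v''$. Repeated use of Lemma 6.1 gives $v'\sim v''$.

Finitely many sets $N_x$ cover $\mathbb T^2$. A partition of unity decomposes every small perturbation of $v$ into such modifications. ∎

**Lemma 6.3 (Transversality).**

1. *Generic maps are dense in $C^\infty(\mathbb T^2;\mathbb S^2)$.*
2. *Any two generic maps of the same degree are equivalent.*
3. *From any smooth map, a trajectory of arbitrarily short duration reaches a generic map.*

*Proof.* If $v$ is not generic, then at some point one of two things happens. Either $dv=0$, or there are local coordinates in which $v=(x_1,v_2)$ and $\partial_2^kv_2=0$ for $k=1,\dots,4$. These conditions define submanifolds of codimension four in the space of $4$-jets.

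Let $\mathcal V$ be a finite-dimensional space of $\mathbb R^3$-valued trigonometric polynomials whose $4$-jets span at each point. The map sending $(x,\phi)\in\mathbb T^2\times\mathcal V$ to the $4$-jet of $\Pi(v+\phi)$ at $x$ is a submersion near $\phi=0$. Sard's theorem gives (1).

Two maps of the same degree are joined by a smooth homotopy $(v_s)$. Since $\dim(\mathbb T^2\times[0,1])=3<4$, all the maps $\Pi(v_s+\phi)$ are generic for almost every small $\phi$. Lemma 6.2 and compactness of $[0,1]$ give (2).

Let $S_t$ be the free flow. For small $t$, the submersion property persists for $S_t\Pi(v+\phi)$. So this map is generic for almost every small $\phi$. Lemma 2.2 joins $v$ to it in time $t$ when $\phi$ is small enough. This gives (3). ∎

*Proof of Theorem 1.1.* The degree is continuous on $H^1(\mathbb T^2;\mathbb S^2)$, so (2) implies (1).

Assume (1). Let the solution evolve freely for a short time $t_0$, after which both it and $\overline m$ are smooth. Let $\delta$ be given by Lemma 2.2 for $\overline m$ on $[t_0,T]$. Choose a generic map $v_1$ within $\delta/3$ of $\overline m(t_0)$ in $C^2$.

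By Lemma 6.3, we reach a generic map $v_0$ in an arbitrarily short time, and $v_0\sim v_1$. By Proposition 6.1, we then reach a state within $\delta/3$ of $v_1$, at a time $s$ arbitrarily close to $t_0$. This state is within $\delta$ of $\overline m(s)$. Lemma 2.2 joins it to $\overline m(T)$.

To obtain a control with compact support in time, perform this construction with a slightly earlier final time, and follow $\overline m$ afterwards. Smooth the junctions inside $\omega$ by Lemma 2.1, and take $u=u[m]$. ∎

*Proof of Corollaries 1.1 and 1.2.* Harmonic maps are stationary free solutions, so Corollary 1.1 follows from Theorem 1.1.

For Corollary 1.2, choose a smooth map which has the degree of $m_0$ and is constant outside a compact subset of $\omega$. Regarded as independent of time, it is a trajectory. The preceding proof used only that $\overline m$ is a trajectory. We can therefore reach this map by time $T$ and hold it there with a stationary field. ∎

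## Appendix A. Construction of the oscillating phase

We prove Lemma 3.3. Lift the obstacle to the plane, with complex coordinate $x$. Time derivatives are taken at fixed $x$. The function $g(x,t)$ is holomorphic in $x$ and analytic in $t$, and $e^{ng}$ is single-valued.

By solving a Dirichlet problem on the disc, choose a nowhere vanishing function $k(x,t)$, holomorphic near the closed obstacle and analytic in $t$, such that
$$A_0=k\exp\Big(\frac{a\,\overline x\,g_t}{4g_x}\Big)$$
has modulus one at $\xi=0$. We decrease $c$ if necessary.

Put $F=ke^{ng}$. Let $x_*$ be the point with coordinates $(-3c,\eta)$. Integrating along the curve of constant $\eta$, define $I_0=F$ and
$$
I_j=\int_{x_*}^x\frac{(x-x')^{j-1}}{(j-1)!}\,\partial_t^jF(x',t)\,dx',\qquad\Theta=\sum_{j=0}^n\frac{(a\overline x/4)^j}{j!}\,I_j .
$$

**Step 1. Asymptotics.** For $j\le2n$, Cauchy's formula on a circle of radius comparable to $j/n$ in the $t$-plane gives
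$$\big|n^{-j}e^{-ng}\partial_t^jF-kg_t^j\big|\le\varepsilon C^j ,$$
uniformly in a fixed complex neighbourhood.

In $I_j$, substitute $g(x')=g(x)-\varepsilon\tau$. Then $|n(x-x')|\le C\tau$ and $|n(x-x')-\tau/g_x|\le C\varepsilon\tau^2$. Integrating against $e^{-\tau}d\tau$, we obtain
$$\big|e^{-ng}I_j-k(g_t/g_x)^j\big|\le\varepsilon C^j\qquad(\xi\ge-2c).$$
Restricting the integral to $\tau\le cn$ changes $e^{-ng}I_j$ and its derivatives by $C^j$ times an exponentially small factor. The restricted expression is holomorphic in $(g,t)$. Hence the same bound holds for all derivatives. Summing over $j$ gives $\Theta=e^{ng}(A_0+\varepsilon A_1)$, with $A_1$ as required.

**Step 2. The equation.** If $x_*$ were fixed, we would have $\partial_{\overline x}I_j=0$ and $\partial_xI_j=\partial_tI_{j-1}$. Since $\Delta=4\partial_x\partial_{\overline x}$, the sum would telescope to
$$a\partial_t\Theta-\Delta\Theta=a\,\frac{(a\overline x/4)^n}{n!}\,\partial_tI_n .$$
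This term and each of its derivatives are bounded by $C^n/n!$.

The additional terms coming from the dependence of $x_*$ on $(x,t)$ are evaluated where $|e^{ng}|=e^{-3cn}$. Their sum, and each of its derivatives, is at most
$$n^Ce^{-3cn}\sum_j\frac{(Cn)^j}{(j!)^2}\le e^{-3cn+C\sqrt n}.$$
Thus $\theta_c=\operatorname{Re}\Theta$ has the stated properties. ∎

## References

1. S. Agmon and L. Hörmander, Asymptotic properties of solutions of differential equations with simple characteristics, *J. Analyse Math.* 30 (1976).
2. A. Agrachev and A. Sarychev, Controllability of 2D Euler and Navier–Stokes equations by degenerate forcing, *Comm. Math. Phys.* 265 (2006).
3. M. Biswas, E. Hausenblas and D. Mukherjee, Landau–Lifshitz–Gilbert equations: controllability by low modes forcing for deterministic version and support theorems for stochastic version, arXiv:2211.04204.
4. G. Carbou, S. Labbé and E. Trélat, Control of travelling walls in a ferromagnetic nanowire, *Discrete Contin. Dyn. Syst. Ser. S* 1 (2008).
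5. K.-C. Chang, W.-Y. Ding and R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, *J. Differential Geom.* 36 (1992).
6. D. Cioranescu and F. Murat, Un terme étrange venu d'ailleurs, *Collège de France Seminar*, Vol. II, Pitman, 1982.
7. J.-M. Coron, *Control and Nonlinearity*, American Mathematical Society, 2007.
8. J.-M. Coron, J. Krieger and S. Xiang, Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy, arXiv:2509.12779.
9. J.-M. Coron and S. Xiang, Global controllability to harmonic maps of the heat flow from a circle to a sphere, arXiv:2402.08990.
10. A. Fursikov and O. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.
11. B. Guo and M.-C. Hong, The Landau–Lifshitz equation of the ferromagnetic spin chain and harmonic maps, *Calc. Var. Partial Differential Equations* 1 (1993).
12. C. Jiao and H. M. Tai, Local exact controllability of Landau–Lifshitz–Gilbert equation, arXiv:2606.18980.
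13. B. F. Jones, Jr., An approximation theorem of Runge type for the heat equation, *Proc. Amer. Math. Soc.* 52 (1975).
14. Y. Liu, Control of harmonic map heat flow with an external field, arXiv:1809.01447.
15. C. Morawetz, Time decay for the nonlinear Klein–Gordon equation, *Proc. Roy. Soc. London Ser. A* 306 (1968).
16. D. Mukherjee, K. Fahim and E. Hausenblas, Sphere constraints and harmonic map flow: controllability and reachability by low-mode forcing, arXiv:2607.05687.
17. M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, *Comment. Math. Helv.* 60 (1985).
18. I. N. Vekua, *New Methods for Solving Elliptic Equations*, North-Holland, 1967.
19. J. Wei, Q. Zhang and Y. Zhou, Finite-time singularity formations for the Landau–Lifshitz–Gilbert equation in dimension two, arXiv:2210.05800.
20. S. Xiang, Controlled harmonic map heat flow and blow-up from the disk to the sphere, arXiv:2609.10129.
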